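# Statistically Secure Oblivious RAM Below the log² n Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** With pseudorandom functions, oblivious RAM (ORAM) on $n$ words has overhead $\Theta(\log n)$. Without cryptographic assumptions, the best overhead for logarithmic-size words has been $O(\log^2 n)$ for over a decade, even for a client with $n^\varepsilon$ words of memory. We give a statistically secure ORAM with amortized overhead $O(\log n\cdot\lceil\log_m n\rceil)$ for a client with $O(m)$ words, for every $m\ge\log^6 n$. For $m=n^\varepsilon$ this is $O(\log n)$, which is optimal. For polylogarithmic $m$ it is $O(\log^2 n/\log\log n)$. For blocks of $\omega(\log n)$ bits, the same bounds hold with server storage only $1+o(1)$ times the size of the data.

## 1. Introduction

### Model

A client simulates an array of $n$ words, each of $w\ge\log n$ bits, on a passive server. Array indices are called *keys*. Requests arrive online. A *probe* reads or writes one server word, and the *overhead* is the amortized number of probes per request.

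The client has $O(m)$ words of private memory and can toss fresh coins. It has no random oracle, so any randomness it wants to reuse must be stored.

As is standard for information-theoretic ORAM, the adversary sees the *trace* but not the stored contents. The trace consists of the address and type of every probe and the boundaries between requests. The adversary is computationally unbounded. It chooses the initial array, chooses requests adaptively, and sees the answers.

A scheme has *error* $\eta$ if there is a simulator, knowing only the parameters, with the following property. For every $t\ge1$, the adversary's view of $t$ requests is within statistical distance $t\eta$ of its view when all answers are correct and the simulator produces the trace.

### Previous results

ORAM is due to Goldreich and Ostrovsky [1]. Larsen and Nielsen [2] proved that every online ORAM has overhead $\Omega(\log(n/m))$. With pseudorandom functions, overhead $O(\log n)$ was reached by Goodrich and Mitzenmacher [3] for $m=n^\varepsilon$, and by OptORAMa [4], building on PanORAMa [5], for constant $m$.

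Ajtai [6] and Damgård, Meldgaard and Nielsen [7] gave the first polylogarithmic schemes without assumptions. Goodrich, Mitzenmacher, Ohrimenko and Tamassia [8] obtained $O(\log^2 n)$ for $m=n^\varepsilon$. Path ORAM [9], building on [10], obtains $O(\log^2 n)$ with a polylogarithmic client; see also Circuit ORAM [11]. These tree schemes have logarithmic bandwidth overhead when data blocks have $\Omega(\log^2 n)$ bits and metadata is moved in smaller units.

For $w=\Theta(\log n)$, we know of no statistically secure scheme with overhead $o(\log^2 n)$ for any $m\le n^{1-\varepsilon}$. A saving of $\log\log n$ is known in a different model, with several non-colluding parties [12].

Onodera and Shibuya [13] introduced *succinct* ORAM, whose server storage is $1+o(1)$ times the data size. For blocks of $\omega(\log n)$ bits, their schemes have overhead $O(\log^2 n)$. The bottleneck is the position map, which they keep in a Path ORAM.

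### New results

Let $m\ge\log^6 n$ and $\sigma=\lceil\log n/\log m\rceil$.

**Theorem 1.** There is an ORAM for $n$ words with $O(m)$ words of client memory, $O(n)$ words of server storage, error $n^{-\Omega(\log n)}$, and overhead $O(\sigma\log n)$. Setup takes $O(\sigma n)$ probes.

| Client memory | Previous overhead | Theorem 1 |
|---|---|---|
| $n^\varepsilon$, $0<\varepsilon<1$ | $O(\log^2 n)$ | $O(\log n)$, optimal by [2] |
| $2^{\sqrt{\log n}}$ | $O(\log^2 n)$ | $O(\log^{3/2} n)$ |
| $\log^6 n$ | $O(\log^2 n)$ | $O(\log^2 n/\log\log n)$ |

**Theorem 2.** For words (blocks) of $B\ge\log n$ bits, Theorem 1 holds with server storage
$$nB\left(1+O\left(\frac1{\log n}+\frac{\log n}{B}\right)\right)\text{ bits.}$$

So for $B=\omega(\log n)$ and $m=n^\varepsilon$, one ORAM is simultaneously succinct, statistically secure, and optimal in overhead.

Like the lower bound, we count probes. The client's amortized computation is polylogarithmic. The constants are large, and we make no claim of practicality.

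### The idea

Without a pseudorandom function, secret addresses must themselves be stored on the server. They are reached through a chain of about $\log n$ pointer cells. Reading a cell exposes it, yet it also holds pointers that other keys need. Known schemes therefore rewrite every cell of the chain obliviously, at cost $\log n$ each.

We instead build a shuffled *network* of pointer cells that contains many disjoint paths. A request follows an unused path, which is then abandoned. The difficulty is to know which cells are unused without touching them. We build the network from nonblocking switches so small that the entire history of a switch fits in one word. These histories are delivered along with the pointers that lead into the switches.

Such small switches are sometimes congested, so this *fast lookup* may give up on an $O(1/\log n)$ fraction of requests. Those requests go to a second structure. Its real accesses must be rare, but they look exactly like idle ones.

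Shuffled pointer trees come from [7, 8], read-once tables from [1, 14], and random labels from [10]. Binned cuckoo tables with separately handled leftovers appear in [4, 5]. Routing through single-use components is also a theme of garbled RAM [15].

## 2. Tools

Throughout, $n$ is sufficiently large, logarithms are binary, $[k]=\{1,\dots,k\}$, and $\ell=\lceil\log n\rceil$. A quantity is *tiny* if it is $n^{-\Omega(\log n)}$. A sum of polynomially many tiny quantities is tiny.

### Sorting

The following is a multiway form of bucket oblivious sort [16].

**Lemma 1.** The client can sort or uniformly shuffle $S=O(n)$ items of $O(1)$ words with $O(\sigma S)$ probes and $O(S)$ space. Up to tiny statistical distance, the output is correct and the trace is independent of input and output. The shuffle needs room for only $(1+O(1/\ell))S$ items, plus $O(\ell)$ bits per item.

*Proof.* If $S\le 2m$, work locally. Otherwise choose $g$ with $z=S/2^g\in[m^{5/6},2m^{5/6})$. Spread the items evenly, in place, over $2^g$ buckets of capacity $\lceil(1+1/\ell)\lceil z\rceil\rceil$. Give each item an independent uniform $g$-bit destination.

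Each pass handles up to $\lfloor\frac16\log m\rfloor$ new bit positions. It loads each group of buckets whose indices differ only in those positions. It moves each item to the bucket that agrees with its destination there, and writes the buckets back padded. There are $O(\sigma)$ passes.

After any pass, a bucket's load is a sum of independent indicators with mean at most $\lceil z\rceil$. It overflows with probability at most $e^{-z/(3\ell^2)}$, which is tiny.

Finally, shuffle each bucket locally, drop the padding, and pack the items from left to right. The trace reveals only the final loads. Conditioned on these, the order is uniform.

To sort, break ties by original position, shuffle, and run $m$-way mergesort. The mergesort's trace depends only on the relative order of its input, which is uniform. ∎

Sorts and scans also let us distribute $S$ items into $k$ groups of exactly $c$ places, padding short groups and truncating long ones. Add $c$ fillers per group, and sort by group with fillers last. Mark the first $c$ items of each group, and sort the marked items to the front. This costs $O(\sigma(S+kc))$ probes.

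### Sealed tables

A *sealed table* has $S$ cells, named $1,\dots,S$, and a public schedule of $Q$ reads.

- To **allocate** it, generate a uniform permutation $\pi$ of $[S+Q]$ and keep it on the server as an ordinary array. The *address* of cell $i$ is $\pi(i)$. Addresses can now be copied into other tables.
- To **fill** it, possibly later, sort the cell contents and $Q$ dummy cells into their addresses.
- The $k$-th scheduled **read** first fetches $\pi(S+k)$. If the client wants a cell, whose address it must already know, it probes that address. Otherwise it makes a *dummy read* at address $\pi(S+k)$.

The total cost is $O(\sigma(S+Q))$ times the cell width in words.

We will never want the same cell twice. Our algorithms will also choose cells by name, never by the numerical value of an address. We may therefore sample $\pi$ lazily, and obtain:

> **(S)** Given everything the adversary has seen, each read of a sealed table goes to a uniformly random address of that table that has not been read before.

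### Active runs

Suppose time is divided into equal units and $k$ units are complete. The binary expansion of $k$ partitions them into aligned runs whose lengths are decreasing powers of two. Call these the *active runs*. A run becomes active only at the moment it ends. A run of length $2^i$ becomes active once every $2^{i+1}$ units and stays active for $2^i$ units.

### Nonblocking networks

**Lemma 2** (Bassalygo–Pinsker [17]). For $K=2^k$ there is a directed acyclic graph with $K$ inputs, $K$ outputs, $O(Kk)$ vertices, bounded degree and depth $O(k)$, with the following property. Given any vertex-disjoint input–output paths, any unused input can be joined to any unused output by a path of unused vertices.

*Proof.* For $M$ divisible by 5, there is a bipartite graph on $M+M$ vertices, of degree at most 8, with an edge between any $3M/5$ left vertices and any $M/5$ right vertices. Indeed, a union of eight random perfect matchings fails with probability at most $4^M(2/5)^{8M/5}<1$.

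Take layers $0,\dots,k$ of $5K$ vertices each. Layer $i$ has one group of $5\cdot2^i$ vertices for each aligned set of $2^i$ inputs. Join each input to its whole group in layer 0. Join each group to each half of its parent group by a graph as above. Attach the outputs by a mirror image that shares layer $k$.

At most a fifth of any group is used, since only paths from its own inputs cross it. By induction, an unused input reaches at least $4/5-1/5=3/5$ of each of its groups through unused vertices. The same holds backwards from an unused output. The two sets meet in layer $k$. ∎

We need only $K=O(\ell^{3/4})$, so these graphs can be found once by exhaustive search in $n^{o(1)}$ time.

## 3. Epochs and records

Let $b$ be the least power of two that is at least $\ell^6$, and put
$$d=\lfloor\tfrac14\log\ell\rfloor,\qquad D=2^d,\qquad E=8D,\qquad T_a=bD^a .$$
Let $L$ be the largest integer with $T_L\le n/D^2$. Put $T=T_L$ and $R=\lceil n/(TD)\rceil$. Then
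$$\tfrac12\ell^{1/4}<D\le\ell^{1/4},\qquad Ld\le\ell,\qquad D^2\le n/T<D^3,\qquad D\le R\le D^2 .$$

An *$a$-epoch* is an aligned interval of $T_a$ requests. For $a\ge1$ it consists of $D$ consecutive $(a-1)$-epochs, called its *parts*. An $L$-epoch is a *phase*.

A *record* consists of a key, a value, a time, and an $O(\ell)$-bit *label* that is used only in Section 6. A phase begins with one initial record per key, of time 0. Every request, read or write, appends a new record of its key to a *log* on the server. The client also keeps the log entries of the current 0-epoch. To answer a request, it suffices to find the newest record of its key.

At the end of a phase, we sort the log together with the initial records to obtain the current array. We then restart everything with fresh randomness. This will cost $O(\sigma n)$ per phase, which is $O(\sigma D^3)=O(\sigma\ell)$ per request. It therefore suffices to describe one phase.

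## 4. The fast lookup

The fast lookup either returns the newest record of the requested key or *gives up*.

The client keeps a secret $b$-wise independent function $h:[n]\to\{0,1\}^{2\ell}$, namely a random polynomial of degree less than $b$ over $\mathrm{GF}(2^{2\ell})$. Let $h_a(x)$ be the first $\log(T_a/D^2)$ bits of $h(x)$. Thus $h_{a+1}$ extends $h_a$ by $d$ bits. The *stage-$a$ fingerprint* of $x$ is the string of $20d$ bits that extends $h_a(x)$ to $h_{a+20}(x)$.

All choices left open in this section follow fixed rules that depend only on $h$ and the keys requested so far.

### 4.1 Switches

For each *stage* $a\in[L]$, each $a$-epoch, and each value $p$ of $h_a$, there is a *switch*. It is a network from Lemma 2 with the following terminals; surplus terminals are ignored.

- **Inputs** $(j,e)\in[D]\times[E]$. Input $(j,e)$ may be used only during part $j$.
- **Record outputs** $(j,e)\in[D]\times[E]$.
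- **Forward outputs.** If $a<L$, there are $E$ for each of the $D$ values of $h_{a+1}$ that extend $p$. If $a=L$, there are 20 for each of the $D^3$ values of $h_{L+3}$ that extend $p$.

A lookup crosses one switch in each of the stages $1,2,\dots$ until it stops. The paths it takes form its *walk*. A path through a switch is described by $O(d)$ bits, so a walk fits in $O(1)$ words. We store each walk in the log.

A switch also has *slots* $(j,e)\in[D]\times[E]$. When part $j$ ends, take all distinct keys $x$ with $h_a(x)=p$ that were requested in that part, whether or not their lookups reached this switch. Place their newest records in slots $(j,1),(j,2),\dots$. If there are more than $E$ such keys, drop the excess and mark the switch *overflowed*.

The *summary* of a switch at the start of a part consists of:

1. its overflow bit;
2. which slots are occupied, and the stage-$a$ fingerprint of the key in each;
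3. for each walk that crossed the switch in an earlier part, its *trail*: its paths in stages $a,\dots,a+19$, as far as it went.

A summary has $O(D^2d)=o(\ell)$ bits. The *port* of input $(j,e)$ consists of that input's address and the summary at the start of part $j$.

### 4.2 Storage

There are three kinds of sealed tables.

**Record tables.** For each stage $a$, each $0\le i<d$, and each aligned run of $2^i$ parts of the current $a$-epoch, one table has a cell for every stage-$a$ slot of those parts. It is allocated at the start of the $a$-epoch. It is filled if and when its run becomes active, taking parts as the time units.

**Base table.** For each of the $TD$ values of $h_{L+3}$ there are 20 identical cells. Each holds the initial records of the keys with that value, truncated to $8R$ records.

**Network tables.** For each stage $a$, a table built at the start of each $a$-epoch has a cell for every vertex of every stage-$a$ switch. The cell holds the addresses of the vertex's out-neighbours. Output cells hold the following.

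- Record output $(j,e)$ points to its own linked list of $d$ further cells in this table. They hold the addresses of slot $(j,e)$ in the $d$ record tables that contain it.
- For $a<L$, the $e$-th forward output for a value $p'$ holds the port of input $(j,e)$ of the stage-$(a+1)$ switch for $p'$. Here the current $a$-epoch is part $j$ of the current $(a+1)$-epoch.
- For $a=L$, the 20 forward outputs for a value hold the addresses of its 20 base cells, one each.

At an epoch boundary, we first update slots and summaries. We then build the new network tables in decreasing order of stage. Finally the client downloads the stage-1 ports for the new 0-epoch. There are $E\cdot T_1/D^2=8b$ of them.

### 4.3 Looking up a key $x$

To *walk* to an output means to choose a path of unused vertices from the current input to that output, and to read its cells in order.

If $x$ was already requested in the current 0-epoch, return its record from the client's log. Otherwise take an unused port of the stage-1 switch for $h_1(x)$, and give up if there is none. Then, for $a=1,\dots,L$, holding a port of the stage-$a$ switch for $h_a(x)$, do the following.

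1. If the switch is overflowed, give up.
2. If some slot has the fingerprint of $x$, choose such a slot $(j,e)$ with $j$ largest. If its record output is used, give up. Otherwise walk to that output and read its list. Read the slot from the active record table that covers part $j$. Return the record if its key is $x$, and give up if not.
3. If no slot has the fingerprint of $x$, walk to an unused forward output for the hash value of $x$. Give up if there is none.

If the lookup passes stage $L$, read the base cell whose address it obtained. Return the record of $x$ if it is there, and otherwise give up.

Dummy reads pad every lookup to one public schedule. For each stage in turn, this schedule makes a fixed number $O(d)$ of network-table reads, then one read of each active record table. It ends with one base-table read.

### 4.4 Analysis

**Lemma 3.**

(a) If a lookup of $x$ reaches step 3 of stage $a$, then $x$ has not been requested earlier in the current $a$-epoch.

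(b) Any returned record is the newest record of $x$.

(c) At every stage, the client knows exactly which vertices of its switch are used. Hence all required paths exist and can be found, and no sealed cell is read twice.

*Proof.* (a) The key was not requested earlier in the current part. This follows from the initial check if $a=1$, and by induction otherwise. The switch is not overflowed, so a request in an earlier part would have left a slot with the fingerprint of $x$.

(b) Suppose step 2 chooses slot $(j,e)$. As in (a), there was no earlier request for $x$ in the current part. A request in a completed part after $j$ would contradict the maximality of $j$. So if the slot holds $x$, it holds the newest record. If the base table is reached, then by (a) the initial record is the newest. The case of the client's log is immediate.

(c) Suppose the lookup is at stage $a$, and an earlier walk, for key $y$, crossed the same switch. Then $h_a(y)=h_a(x)$. Let $a'\le a$ be least such that the two requests lie in the same $a'$-epoch. If $a'=0$, the earlier walk is in the client's log.

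Otherwise the earlier walk crossed our stage-$a'$ switch in an earlier part. Its trail is therefore in the summary we received at stage $a'$. If $a'=a$, this trail covers stage $a$. If $a'<a$, our lookup reached step 3 at stage $a'$, so $y$ has a slot there whose fingerprint differs from that of $x$. Thus
$$h_{a'+20}(y)\ne h_{a'+20}(x).$$
Since $h_a(y)=h_a(x)$, this forces $a\le a'+19$, and again the trail covers stage $a$.

The forward outputs on a trail identify the switches it crosses. The client can thus list exactly the paths already taken through its switch.

Each port is obtained at most once, so the current input is unused and Lemma 2 applies. Each list cell, record cell and base cell is reached through a single output, so it too is read at most once. ∎

**Lemma 4.** Fix the keys requested in a phase, independently of $h$. Except with tiny probability, at most $b/(12\ell)$ lookups give up in each 0-epoch.

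*Proof.* Fix a 0-epoch, and let $X$ be its set of keys, so $|X|\le b$. A *test* consists of a set $Y\supseteq X$, a hash prefix $h_k$, and a threshold $c$. A key $x\in X$ is *crowded* if at least $c$ keys of $Y\setminus\{x\}$ share $h_k(x)$. Let $\mu$ be $|Y|$ divided by the number of values of $h_k$. We use the following $O(LD)$ tests, where $a$ ranges over $[L]$.

| Type | $Y$ | Prefix | $c$ | Bound on $\mu$ |
|---|---|---|---|---|
| I | $X$ and the keys of any one part of the current $a$-epoch | $h_a$ | $8D$ | $2D$ |
| II | keys of the current $a$-epoch | $h_{a+20}$ | $1$ | $D^{-18}$ |
| III | keys of the phase | $h_{L+3}$ | $20$ | $1/D$ |
| IV | $[n]$ | $h_{L+3}$ | $8R$ | $R$ |

For large $n$, every test has $\mu^c/c!\le\ell^{-4}$ and $c+1\le9\sqrt\ell$.

We first show that a lookup of $x$ gives up only if $x$ is crowded in some test.

- An overflowed switch makes $x$ crowded in a test of type I.
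- Suppose all $E$ ports into the required stage-$a$ switch have been taken in the current part. By the initial check or Lemma 3(a), they were taken by distinct keys other than $x$. This is again type I.
- In the same way, exhausting the forward outputs at stage $L$ gives type III.
- Absence from the base cell gives type IV.
- Suppose step 2 chooses slot $(j,e)$ and $x$ is not crowded in type II. Then the slot holds $x$. Only an earlier lookup of $x$, made after part $j$, could have used its record output. The proof of Lemma 3(b) shows that there was none. So step 2 succeeds.

A key gives up at most once per 0-epoch. It therefore suffices to show that each test has fewer than $b/\ell^3$ crowded keys, because $O(LD)\cdot b/\ell^3\le b/(12\ell)$.

Call a set of $c+1$ keys of $Y$ a *cluster* if its keys share the tested prefix and at least one lies in $X$. A prefix value with $r\ge1$ crowded keys yields at least
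$$\max\{1,\lfloor r/(c+1)\rfloor\}\ge r/(2(c+1))$$
disjoint clusters. So $b/\ell^3$ crowded keys yield $u=\lceil b/(18\ell^{7/2})\rceil$ disjoint clusters.

These involve at most $b$ keys, whose hash values are independent. Choose one key of $X$ for each cluster, and then its $c$ companions. The union bound gives probability at most
$$\binom bu\left(\frac{\mu^c}{c!}\right)^u\le\left(\frac{eb}{u\ell^4}\right)^u\le\left(\frac{18e}{\sqrt\ell}\right)^u .$$
This is tiny, since $u\ge\ell^{5/2}/18$. Sum over all tests and 0-epochs. ∎

**Lemma 5.** The fast lookup and its maintenance take $O(\sigma\ell)$ amortized probes per request, $O(n)$ server words, and $O(m)$ client words. Setup costs $O(\sigma n)$.

*Proof.* Consider one $a$-epoch with $a<L$. It has $T_a/D^2$ switches of $O(D^2d)$ cells each. So its network table has $O(dT_a)$ cells and $O(dT_a)$ scheduled reads. A part has $ET_a/D^2=8T_{a-1}$ slots. So the record tables together also have $O(dT_a)$ cells and reads.

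When a part ends, $O(1)$ sorts and scans of its log entries produce its slot contents and trails, padded to $E$ per switch. One more scan updates the summaries. The wiring is public, so copying addresses, ports and slots into the arrays that fill the tables uses a fixed pattern of probes.

Stage $a$ thus costs $O(\sigma dT_a)$ per $a$-epoch, or $O(\sigma d)$ per request. Over all stages this is $O(\sigma Ld)=O(\sigma\ell)$.

Stage $L$ differs only in having a larger network table, of $O(TDd)=O(n)$ cells. The base table has $O(TDR)=O(n)$ words. These two tables cost $O(\sigma n/T)=O(\sigma\ell)$ per request.

Total server space is $O(n+\sum_a dT_a)=O(n)$. Outside of sorting, the client stores $O(b)$ words. ∎

## 5. An ORAM for rare requests

A *call* to the next structure is either *real*, reading and possibly changing one entry, or *idle*.

**Lemma 6.** There is a structure holding $n$ entries of $O(1)$ words that works correctly provided any $b$ consecutive calls include at most $b/(3\ell)$ real ones. It uses $O(n)$ server words, $O(m)$ client words, $O(\sigma n)$ probes for setup, and $O(\sigma\ell)$ amortized probes per call. Its trace consists of fixed-pattern probes, sorts, shuffles, and sealed reads with write-back, all on a public schedule.

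*Proof.* Let $I\le\ell$ be least with $2^{I+1}b\ge n$. We use sealed tables $A_1,\dots,A_I$, where $A_i$ has $2^{i-1}b$ cells and the same number of scheduled reads.

An *item* is either an entry, which covers its own key, or a *link*. A link consists of an interval of keys, a table index, and the address of a cell. That cell holds at most four items that partition the interval. Links stored in $A_i$ point only to tables of larger index.

The client keeps a *root list* of items that partition $[n]$. The root list and the nonempty cells form a forest whose leaves are the $n$ entries.

*Calls.* A real call for $x$ goes through $i=1,\dots,I$. If the root item covering $x$ is a link into $A_i$, it reads that cell and replaces the link by the cell's items. Otherwise it makes a dummy read. In both cases it erases the probed cell. At the end, the entry of $x$ is in the root list, where it can be read and changed. An idle call does the same with dummy reads only.

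*Rebuilds.* For $0\le i\le I$, let $F_i$ be the set of items in the root list or in $A_1,\dots,A_i$, excluding links into $A_1,\dots,A_i$. These items partition $[n]$.

After $\tau b$ calls, perform a rebuild of *depth* $i$, where $i\le I$ is largest such that $2^{i-1}$ divides $\tau$:

1. Extract $F_i$ as a list sorted by key.
2. For $j=i,\dots,1$, pack the list into a new table $A_j$, four consecutive items per cell. Then replace the list by the links to the nonempty cells.
3. Make the final list the root list.

The list packed into $A_j$ is padded to length $2^{j+1}b$. Setup is a rebuild of depth $I$ from the $n$ entries.

*Capacity.* We claim that always $|F_j|\le2^{j+1}b$. For $j=I$ this holds because $|F_I|=n$. Proceed downwards in $j$.

A rebuild of depth greater than $j$ occurs every $2^jb$ calls. It leaves $|F_j|=\lceil|F_{j+1}|/4\rceil\le2^jb$. Other rebuilds do not change $F_j$. A real call increases $|F_j|$ by at most $3\ell$, and there are at most $2^jb/(3\ell)$ real calls before the next rebuild of depth greater than $j$. This proves the claim.

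So all lists fit, and the root list $F_0$ has at most $2b$ items.

*Cost.* A rebuild of depth $i$ costs $O(\sigma2^ib)$ and occurs at most once every $2^{i-1}b$ calls. Summing over $i$ gives $O(\sigma\ell)$ per call. ∎

We call this structure the *sparse ORAM*.

## 6. The complete scheme

The sparse ORAM cannot absorb every write. We use it to store each key's label, which changes only when a lookup gives up. The label then locates the key's newest record in a set of hash tables.

A label consists of an $\ell$-bit string and three numbers in $[8b]$. Initial records get independent uniform labels. The *current label* of a key is the label of its newest record. The sparse ORAM starts with the initial records as its entries.

### 6.1 Hash tables

Take 0-epochs as the time units. When a run of $2^i$ of them becomes active, build a table for it as follows.

Take the newest record of each key requested in the run. Distribute these records into $2^i$ bins by the first $i$ bits of their labels, padding each bin to $2b$ records. In the table, each bin has $8b$ positions. A record may occupy any of the three positions of its bin named by its label.

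The client loads each bin, computes a maximum matching of records to positions, and writes out all $8b$ positions. Unmatched records are *leftovers*.

For each bin, the client then makes exactly $12\ell^4$ calls to the sparse ORAM. Every $12\ell$-th call stores one leftover, if any remains, as the entry of its key. All other calls are idle.

Call a bin *bad* if it receives more than $2b$ records or has more than $\ell^3$ leftovers.

**Lemma 7.** If the records have independent uniform labels, a given bin is bad with tiny probability.

*Proof.* Its expected load is at most $b$, so the load exceeds $2b$ with probability at most $e^{-b/3}$.

Suppose the load is at most $2b$ and there are more than $\ell^3$ leftovers. By the defect form of Hall's theorem, some $u>\ell^3$ records have all their choices within a set of $u$ positions. This has probability at most
$$\sum_{\ell^3<u\le2b}\binom{2b}u\binom{8b}u\left(\frac u{8b}\right)^{3u}\le\sum_{\ell^3<u\le2b}\left(\frac{e^2u}{32b}\right)^u\le2^{-\ell^3}.\qquad∎$$

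### 6.2 Serving a request for $x$

1. Run the fast lookup, and draw a fresh uniform label $\lambda'$.
2. If the lookup succeeded, make an idle call to the sparse ORAM and set $\lambda=\lambda'$. If it gave up, make a real call for $x$. Let $\lambda$ be the label in the entry, and replace that label by $\lambda'$.
3. In every active hash table, read the three positions specified by $\lambda$.
4. If the lookup succeeded, use its record. Otherwise use the record of $x$ with the latest time among the entry from step 2 and the positions from step 3.
5. Answer the request and append a new record of $x$ to the log. Its label is unchanged if the lookup succeeded, and is $\lambda'$ otherwise.

### 6.3 Proof of Theorem 1

Let *Bad* be the event that some bin is bad or that more than $b/(12\ell)$ lookups give up in some 0-epoch. The client detects this event and aborts.

**Correctness until Bad.** Any $b$ consecutive calls to the sparse ORAM include step-2 calls from at most two 0-epochs. They also include at most $b/(12\ell)+1$ calls that store leftovers. So at most $b/(4\ell)+1\le b/(3\ell)$ of them are real, and Lemma 6 applies.

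The entry of $x$ in the sparse ORAM always has the current label of $x$, together with the value and time of some record of $x$. Steps 2 and 5 preserve this. Storing a leftover also preserves it, because a leftover is the newest record of its key at that moment.

If the fast lookup succeeds, the answer is correct by Lemma 3. Suppose it gives up. Then $x$ was not requested earlier in the current 0-epoch.

If $x$ has not been requested in this phase, its entry is its initial record. Otherwise its newest record lies in an active run and carries the label $\lambda$. That record was either placed in one of the positions read in step 3, or stored as the entry of $x$. In the latter case it is still the entry, since $x$ has not been requested again. So step 4 finds it.

**Cost.** Each run length contributes at most one bin per 0-epoch on average, and there are at most $\ell$ run lengths. Building hash tables therefore costs $O(\sigma\ell)$ probes per request. It also adds at most $12\ell^5/b\le1$ sparse-ORAM calls per request. Step 3 costs $O(\ell)$ probes.

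Together with Lemmas 5 and 6, this gives overhead $O(\sigma\ell)$, setup cost $O(\sigma n)$, server space $O(n)$, and client space $O(m)$.

**Security.** By Lemma 1, at tiny cost in statistical distance, we may replace all sorts and shuffles by ideal ones with simulated traces. What remains of the trace is fixed-pattern probes, sealed reads (with write-backs in the sparse ORAM), and the probes of step 3. All follow a public schedule.

Define an experiment $H$ that never aborts. The adversary receives correct answers. Each sealed read is replaced by a uniformly random unread address of its table. Step 3 uses the label $\lambda$ prescribed by the scheme: the current label of $x$ if the lookup gives up, and a fresh label otherwise. Labels are updated as in step 5. This is well defined, because giving up depends only on $h$ and the requested keys.

In $H$ the following invariant holds between requests:

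> Conditioned on $h$ and the adversary's view so far, the current labels of the $n$ keys are independent and uniform.

It holds initially. A request uses either a fresh label that is then discarded, or a current label that is then replaced by a fresh one. Either way $\lambda$ is uniform and independent of $h$ and the past view, and the invariant is preserved.

This has three consequences.

1. The view in $H$ is exactly the ideal view for a simulator that uses independent uniform labels in step 3.
2. The whole view, including the adaptively chosen requests, is independent of $h$. So Lemma 4 applies.
3. A hash table is built from current labels of distinct keys, and the set of those keys is determined by the view. So Lemma 7 applies.

Hence Bad has tiny probability in $H$.

Until Bad occurs, the real scheme answers correctly and never reads a sealed cell twice. By property (S), it can be coupled with $H$ so that the two views agree up to that point. The error per phase is therefore tiny. Phases use fresh randomness, so their errors add. This proves Theorem 1. ∎

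## 7. Succinct storage: proof of Theorem 2

We use the shelter scheme of [1] with a large shelter. Let $U=\lceil n/\ell\rceil$. The server holds three structures.

- An array $A$ contains the $n$ data blocks and $U$ dummy blocks. Each has an $O(\ell)$-bit identifying tag.
- A *location map* records where each of these blocks is. It is an instance of Theorem 1 with $n+U$ words of $O(\ell)$ bits.
- A *shelter* has room for $U$ tagged blocks. It is an instance of Theorem 1 with $B$-bit words.

Tags and short words are packed into $B$-bit server blocks, so probing one costs $O(1)$ block probes.

Work in periods of $U$ requests. At the start of a period, shuffle $A$ in place by Lemma 1. Then sort the (tag, position) pairs and set up the location map from them.

Serve the $k$-th request of the period, for key $x$, as follows.

1. Look up the locations of $x$ and of the $k$-th dummy block.
2. Let $y=x$ if $x$ is still in $A$. Otherwise let $y$ be that dummy.
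3. Read $y$ from $A$, write it to place $k$ of the shelter, and update its location. Append the position just read to a list on the server.
4. Serve the request for $x$ from the shelter.

At the end of the period, copy place $k$ of the shelter to the $k$-th listed position of $A$, for every $k$. Then $A$ again holds every block with its current value.

**Security.** Every request makes the same number of accesses to each of the two inner ORAMs. By Theorem 1, we may replace them by their simulators. The positions read in $A$ during a period belong to distinct blocks under a fresh uniform permutation. Each is therefore uniform among the positions not yet read. The final writes go to positions the adversary has already seen. So the whole trace can be simulated, with tiny error per request.

**Cost.** A request costs $O(\sigma\ell)$ amortized probes in the inner ORAMs. The work between periods costs $O(\sigma n+U\sigma\ell)$, which is also $O(\sigma\ell)$ per request.

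**Space.** The array $A$, including room for the shuffle, takes $(1+O(1/\ell))(n+U)$ blocks. The shelter takes $O(U)$ blocks. Everything else takes $O(n\ell)$ bits. The total is $nB(1+O(1/\ell+\ell/B))$ bits. ∎

## 8. What remains open

Theorem 1 and [2] determine the overhead of statistically secure ORAM, up to a constant factor, for $n^\varepsilon\le m\le n^{1-\varepsilon}$. For smaller clients a gap of $\log n/\log m$ remains.

That factor enters Theorem 1 only through Lemma 1. Any oblivious sort and shuffle with $\sigma\ge1$ probes per item gives overhead $O(\sigma\log n)$. Consequently, a superlogarithmic lower bound for statistically secure ORAM with $m\ge\log^6 n$ would imply a superlinear lower bound for oblivious sorting or shuffling. Boyle and Naor [18] relate bounds of this kind to open problems in circuit complexity.

We have not obtained worst-case bounds, perfect security, or an improvement for clients with $O(\log n)$ words.
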